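\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Gagliardo-Nirenberg inequalities with polynomial symbols]
{On Gagliardo-Nirenberg Inequalities with arbitrary polynomial symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35A23, 42B10}
\keywords{Gagliardo-Nirenberg Inequality, Fourier restriction, Knapp example}

\begin{abstract}
We show that Knapp examples determine, up to endpoints, the Gagliardo-Nirenberg inequalities
for polynomial symbols and the $L^2$ restriction estimates for smooth submanifolds of $\R^d$,
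without curvature assumptions. In the $L^2$-setting all exponents are covered if $d\leq 6$.
The exponents up to the Stein-Tomas exponent are covered if $d\leq 9$.
\end{abstract}

\maketitle

\section{Introduction}

Extending a result of Fern\'andez, Jeanjean, Mandel and Mari\c{s} \cite{FJMM}, Mandel \cite{Ma}
studied the inequalities
\begin{equation}\label{eq:GN}
  \|u\|_q\les \|P_1(D)u\|_{r_1}^{1-\kappa}\|P_2(D)u\|_{r_2}^{\kappa}
  \qquad (u\in\mathcal S(\R^d))
\end{equation}
for symbols that vanish on a smooth compact hypersurface. His sufficient conditions depend on the
number of non-vanishing principal curvatures, and this number does not determine the true range of
exponents. Characteristic sets that are singular or unbounded are left open in
\cite[Remark~1(d)]{Ma}. Here we ask which exponents are admissible for an \emph{arbitrary}
polynomial symbol.

The underlying difficulty is the $L^2$ Fourier restriction problem for degenerate varieties. For
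hypersurfaces of finite type in $\R^3$, including all analytic ones, it was solved in the monograph
of Ikromov and M\"uller \cite{IM} by means of Newton polyhedra in two variables. The literature in
higher dimensions treats special classes, such as non-degenerate curves \cite{Dr}, hypersurfaces
with some non-vanishing curvatures \cite{Gre} or quadratic manifolds (see \cite{CLMP} and the
references there). Fourier decay for a class of degenerate hypersurfaces in $\R^4$ was recently
determined in \cite{IT}. The general necessary condition is Oberlin's condition \cite{Ob,Gr}, which
bounds the measure of an ellipsoid by a power of its volume and thereby collects all Knapp
examples. We prove that it is also sufficient, up to endpoints, under the following assumption.
\begin{itemize}
  \item[(A)] Either $d\leq 6$ and $2\leq q\leq\infty$, or $7\leq d\leq 9$ and
  $2\leq q\leq \frac{2(d-2)}{d-4}$.
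\end{itemize}
In particular, (A) holds whenever $d\leq 9$ and $2\leq q\leq\frac{2(d+1)}{d-1}$.

We first state our results for the model inequality
\begin{equation}\label{eq:model}
  \|u\|_q\les \|P(D)u\|_{r_1}^{1-\kappa}\|u\|_{r_2}^{\kappa}\qquad (u\in\mathcal S(\R^d)),
\end{equation}
where $\kappa\in[0,1]$ and $P$ is any complex polynomial that has a real zero and satisfies
$|P(\xi)|\to\infty$ as $|\xi|\to\infty$. The zero set may have any dimension and any singularities.
For $\Omega\subset\R^d$ let $V(\Omega)$ be the supremum of the volumes of the ellipsoids contained
in $\Omega$. Being semialgebraic, the function $a\mapsto V(\{|P|\leq a\})$ is comparable to
$a^{1/\gamma_0}$ for $a\leq 1$ and to $a^{1/\gamma_\infty}$ for $a\geq 1$, with positive rational
numbers $\gamma_0,\gamma_\infty$. We write
$$
  \gamma:=\frac{1-\kappa}{r_1}+\frac{\kappa}{r_2}-\frac1q .
$$

\begin{thm}\label{thm:window}
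  Assume $2\leq d\leq 9$ and
  \begin{equation}\label{eq:window}
    \frac{2(d+1)}{d+3}\leq r_1,r_2\leq 2\leq q\leq\frac{2(d+1)}{d-1}.
  \end{equation}
  Then \eqref{eq:model} holds if $(1-\kappa)\gamma_0<\gamma<(1-\kappa)\gamma_\infty$, and it holds
  only if $(1-\kappa)\gamma_0\leq\gamma\leq(1-\kappa)\gamma_\infty$.
\end{thm}

For $P=|\xi|^2-1$ we have $\gamma_0=\frac{2}{d+1}$ and $\gamma_\infty=\frac2d$, in agreement with
\cite[Theorem~1]{Ma}. For larger $q$, ellipsoids that are not contained in the sublevel sets matter
as well.

\begin{thm}\label{thm:L2}
  Assume (A) and $r_1=r_2=2$. Let $I$ be the interval of all $\kappa\in\R$ such that
  $$
    |\{\xi\in R:|P(\xi)|\leq a\}|\les a^{2(1-\kappa)}|R|^{2/q}
    \quad\text{for all $a>0$ and all ellipsoids $R$.}
  $$
  Then \eqref{eq:model} holds if $\kappa$ is an interior point of $I$, and it fails if
  $\kappa\notin I$.
\end{thm}

General pairs $P_1,P_2$, whose characteristic sets may be unbounded, are treated in
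Theorem~\ref{thm:unbounded}. All these results come from a uniform estimate for semialgebraic
measures, Theorem~\ref{thm:main}. It also yields the following restriction theorem.

\begin{thm}\label{thm:restriction}
  Let $M\subset\R^d$ be a $C^\infty$ submanifold of any dimension with surface measure $\sigma_M$,
  and let $M_0\subset M$ be compact.
  \begin{itemize}
    \item[(i)] Assume (A), $2<q<\infty$ and $\sigma_M(R)\les|R|^{2/q}$ for all ellipsoids $R$. Then
    $\|\hat f\|_{L^2(M_0,\sigma_M)}\les\|f\|_r$ for $1\leq r<q'$. Conversely, this estimate for
    $r=q'$ implies $\sigma_M(M_0\cap R)\les|R|^{2/q}$.
    \item[(ii)] Assume $2\leq d\leq 9$ and that $M$ is a hypersurface with Gaussian curvature
    $\mathcal K$. Then
    $$
      \int_{M_0}|\hat f|^2|\mathcal K|^{\frac1{d+1}}\,d\sigma_M\les\|f\|_r^2
      \qquad\text{for }1\leq r<\frac{2(d+1)}{d+3}.
    $$
  \end{itemize}
\end{thm}

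So the critical $L^2$ restriction exponent of every compact smooth submanifold of $\R^d$ with
$d\leq 6$ is the Knapp exponent. Part (ii) is the affine Stein-Tomas inequality in the optimal open
range. The closest earlier results that we know concern surfaces in $\R^3$ \cite{CKZ,Li} and convex
analytic hypersurfaces in $\R^3$ and $\R^4$ \cite{LO}.

\begin{rem}~
  \begin{itemize}
    \item[(a)] In contrast to \cite{IM,LO,Ma}, we do not obtain endpoint estimates. In particular,
    the scale-invariant conjecture at the end of \cite{Ma} is not settled here.
    \item[(b)] We know of no counterexample when (A) fails. This assumption enters only through
    Proposition~\ref{prop:partition}.
  \end{itemize}
\end{rem}

The proof runs as follows. A neighbourhood of a semialgebraic set splits into parts that look flat
on large discs. On each part, two functions interact only if their supports are joined by an affine
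subspace normal to one of these discs. We cut the support of a given function into cells of equal
mass such that each subspace meets few cells. This is the polynomial partitioning of Guth and Katz
\cite{GK}, which Guth \cite{Gu} brought to restriction theory. The resulting loss is compensated by
a decrease of Oberlin's constant at the next scale. The compensation can fail only if the mass lies
on a variety that contains many subspaces, and projective differential geometry shows that such a
variety is foliated. No normal forms or oscillatory integral estimates are needed for
Theorem~\ref{thm:main}. The use of semialgebraic geometry for uniform estimates is inspired by
\cite{BGZZ}, and we pass from polynomials to smooth functions as in \cite{LY}.

\section{Preliminaries}

The Fourier transform is unitary, $B_t$ is the closed ball of radius $t$ about the origin, and
$$
  p:=q',\qquad \theta:=1-\frac2q=\frac2p-1 .
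$$
The letters $R,E$ denote ellipsoids, and $S$ denotes an ellipsoid centered at the origin with polar
$S^*$. For a finite measure $\mu$ we put $\mu_S:=\mu*|S|^{-1}\ind_S$ and
\begin{align*}
  N(\mu,E)&:=\sup\Big\{\int|\hat f|^2\,d\mu:\ \supp f\subset E,\ \|f\|_p\leq 1\Big\},\\
  K(\mu,S)&:=\sup\big\{\mu(R)|R|^{-2/q}:\ R\text{ contains a translate of }S\big\}.
\end{align*}
Without the constraints involving $E$ and $S$ we write $N(\mu)$ and $K(\mu)$. A set or a
non-negative function in place of $\mu$ stands for the corresponding absolutely continuous measure.
Both quantities are monotone and subadditive in $\mu$ and invariant under translations, and they
transform in the same way under linear maps. By duality,
\begin{equation}\label{eq:duality}
  \|u\|_q^2\leq N(\Omega)\|u\|_2^2\ \text{ if $\hat u=0$ outside $\Omega$},
  \qquad \|m(D)\|_{p\to q}\leq N(|m|).
\end{equation}

\begin{lem}\label{lem:basic}
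  We have $N(\mu,S^*)\les N(\mu_S,S^*)\leq N(\mu_S)\les N(\mu,S^*)$ and $K(\mu)\les N(\mu)$.
\end{lem}
\begin{proof}
  We may assume $S=B_1$. If $\supp f\subset B_1$, then $|\hat f|^2\les|\hat f|^2*w$ for a fixed
  rapidly decaying $w$. Since $w$ is dominated by a summable combination of translates of
  $\ind_{B_1}$, the first inequality follows. Next let $0\neq\psi\in C_0^\infty(B_1)$ be even and
  non-negative, so that $|\hat\psi|\gtrsim 1$ on $B_1$. Plancherel's Theorem in $z$ gives
  \begin{equation}\label{eq:gabor}
    (|\hat f|^2*|\hat\psi|^2)(\xi)=\int|\mathcal F(\psi(\cdot-z)f)(\xi)|^2\,dz .
  \end{equation}
  We integrate against $\mu$ and use $\int\|\psi(\cdot-z)f\|_p^2\,dz\les\|f\|_p^2$, which is
  Minkowski's Inequality for $p\leq 2$. Finally, $K\les N$ follows by choosing $\hat f$ to be a bump
  function adapted to $R$.
\end{proof}

The \emph{complexity} of a semialgebraic set bounds the number of variables as well as the number
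and the degrees of the defining polynomials. We freely use the Tarski-Seidenberg Theorem and cell
decomposition \cite{BCR}, which are uniform for bounded complexity. Implicit constants may depend on
$d,q,\eps$ and the complexity, but never on the coefficients.

\begin{lem}\label{lem:cover}
  Let $A,\Omega\subset\R^d$ be bounded and semialgebraic.
  \begin{itemize}
    \item[(i)] If $\dim A\leq d-c$ and $L\geq 1$, then
    \begin{equation}\label{eq:beta}
      K(A+B_3,B_L)\les L^{-\beta}K(A+B_3,B_1),\qquad
      \beta:=\Big(c-\theta\,\frac{d+c}{2}\Big)_+ .
    \end{equation}
    \item[(ii)] If $\theta\leq\frac{2}{d+1}$ and $|\Omega|>0$, then
    $K(\Omega)\les V(\Omega)^\theta(|\Omega|/V(\Omega))^\eps$ for all $\eps>0$.
  \end{itemize}
\end{lem}
\begin{proof}
  Put $k=d-c$. By the Yomdin-Gromov Lemma \cite{Bu}, $A\cap B_4$ is covered by $O(1)$ images of the
  cube $(0,1)^k$ under maps with $C^2$-norm $O(1)$. We subdivide into cubes of side about
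  $L^{-1/2}$ and apply Taylor's formula. This shows:
  \begin{itemize}
    \item[$(*)$] $(A+B_{3/L})\cap B_1$ is covered by $O(L^{k/2})$ ellipsoids of volume
    $O(L^{k/2-d})$, each of which contains a ball of radius $1/L$.
  \end{itemize}
  If $R$ contains a ball of radius $L$, we apply $(*)$ after mapping $R$ affinely onto $B_1$. Then
  $(A+B_3)\cap R$ is covered by $O(L^{k/2})$ ellipsoids of volume $O(L^{k/2-d}|R|)$ that contain
  unit balls. As $\frac k2+(1-\theta)(\frac k2-d)=-c+\theta\frac{d+c}2$, this proves (i) for
  $\beta>0$. For $\beta=0$ there is nothing to prove.

  In (ii), consider $R$ with $|R|>L^dV(\Omega)$. After mapping $R$ onto $B_1$ we have
  $\Omega\subset\partial\Omega+B_{1/L}$, so $(*)$ applies with $k=d-1$. The other ellipsoids satisfy
  $|\Omega\cap R||R|^{-2/q}\leq(L^dV(\Omega))^\theta$. Hence
  $$
    K(\Omega)\leq\max\big\{CL^{-1+\theta\frac{d+1}2}K(\Omega),\,(L^dV(\Omega))^\theta\big\}.
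  $$
  For $\theta<\frac2{d+1}$ a large $L$ gives $K(\Omega)\les V(\Omega)^\theta$. The case of equality
  follows because $K(\Omega)$ is log-convex in $\theta$ and equals $|\Omega|$ for $\theta=1$.
\end{proof}

\section{Physical space analysis}

A $c$-\emph{flat} is an affine subspace of dimension $c$. We begin with the geometric input, which
is in the spirit of the classification of varieties with many lines \cite{Ro}. Step~2 of its proof
is an argument of Hwang and Mok \cite{HM}.

\begin{lem}\label{lem:foliation}
  Let $Y\subset\C^d$ be an irreducible variety of dimension $y$ that lies in no hyperplane. Assume
  $c\geq 1$, $1\leq y-c\leq 3$ and $y-c<d-y$. Then every point of $Y$ outside a proper subvariety is
  the center of an open ball $U$ with the following property. There are finitely many holomorphic
  maps $F_i$ on $Y\cap U$ such that each fibre of each $F_i$ lies in a hyperplane, and for every
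  $c$-flat $\Pi\subset Y$ meeting $U$ some $F_i$ is constant on $\Pi\cap U$.
\end{lem}
\begin{proof}
  \textbf{Step 1:} Let $M\subset\C^d$ be a connected complex submanifold. Assume that its second
  fundamental form at each point vanishes on an irreducible cone $\Gamma$ that spans the tangent
  space and has codimension $k\leq 2$ in it. We claim that $M$ lies in a flat of dimension at most
  $\dim M+\frac{k(k+1)}2$.

  By Castelnuovo's bound, at most $\frac{k(k+1)}2$ linearly independent quadrics vanish on $\Gamma$.
  So the second osculating space has at most the stated dimension. At a general point, the partial
  derivatives of the cubics in the third fundamental form belong to the second fundamental form
  \cite{GH}. These cubics are thus singular along $\Gamma$, so they vanish on its secant variety.
  The secant variety of an irreducible projective variety is linear unless its dimension is larger
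  by at least two. Since $k\leq 2$, it is the whole space. Hence the third fundamental form
  vanishes, and $M$ lies in its second osculating space.

  \textbf{Step 2:} The directions of the lines in $Y$ through $x$ form an algebraic cone. After a
  proper subvariety containing the singular locus is removed, its irreducible components
  $\Gamma_i(x)$ locally form holomorphic families, and their linear spans $\cD_i(x)$ form
  holomorphic subbundles of $TY$. If $\alpha\in\Gamma_i(x)$ lies in no other component, then
  $\alpha\in\Gamma_i(x+t\alpha)$ for small $t$. We drop the index and claim that $\cD$ is integrable
  if $\Gamma$ has codimension at most one in $\cD$.

  Let $\tilde Y$ be a resolution of the projective closure of $Y$ that is an isomorphism over the
  smooth locus. If $x$ is very general, all rational curves through $x$ are free
  \cite[Theorem~II.3.11]{Ko}. Take a general $\alpha\in\Gamma(x)$ and the corresponding line $\ell$,
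  lifted to $\tilde Y$. Then $T\tilde Y|_\ell=\bigoplus\mathcal O(a_j)$ with $a_j\geq 0$. Let $T^+$
  be the sum of the terms with $a_j>0$, and let $x'\in\ell$ be close to $x$. The sections vanishing
  at $x'$ take values in $T^+$, and their derivatives at $x'$ fill $T^+_{x'}$. Since
  $H^1(\mathcal O(a_j-1))=0$, each of them comes from a deformation of $\ell$ that fixes $x'$. The
  deformed curves have degree one, so they are lines with directions in $\Gamma(x')$. Hence
  $T^+_{x'}\subset\cD(x')$.

  Now let $\alpha(s)$ be a general curve in $\Gamma(x)$. The $s$-derivative of the surface
  $x+t\alpha(s)$ is a section vanishing at $x$, so this surface is tangent to $\cD$ for small $t$.
  Let $b$ be a scalar component of the Frobenius bracket $\Lambda^2\cD\to TY/\cD$. It vanishes on
  the tangent planes of the surface, and $t\to 0$ gives $b_x(\alpha,T_\alpha\Gamma(x))=0$. If
  $\Gamma=\cD$, this means $b_x=0$. Suppose that $\Gamma$ is a hypersurface in $\cD$ and
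  $b_x\neq 0$. The one-form $b_x(\alpha,d\alpha)$ vanishes on $\Gamma(x)$, and so does its
  differential. Thus $b_x$ has an isotropic hyperplane, which forces $b_x=\lambda_1\wedge\lambda_2$.
  Then $\lambda_1d\lambda_2=\lambda_2d\lambda_1$ on $\Gamma(x)$, so $\Gamma(x)$ lies in a hyperplane
  of $\cD(x)$. This is a contradiction. By continuity $b=0$ everywhere.

  \textbf{Step 3:} Call $i$ relevant if $\dim\Gamma_i>c$ or if $\Gamma_i$ is a linear space of
  dimension $c$. In the first case $\Gamma_i$ has codimension $k\leq y-c-1\leq 2$ in $TY$. If
  $\cD_i=TY$, Step~1 would give $d-y\leq\frac{k(k+1)}2\leq y-c$, contrary to our assumption. So in
  both cases $\cD_i$ has rank at most $y-1$, and $\Gamma_i$ has codimension at most one in $\cD_i$.
  By Step~2 there is a local submersion $F_i$ whose fibres are the connected local leaves of
  $\cD_i$. General lines with directions in $\Gamma_i$ locally lie in these leaves. By Step~1, each
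  leaf lies in a flat of dimension at most $y<d$.

  Finally let $U$ be a small ball and $\Pi\subset Y$ a $c$-flat meeting $U$. The analytic sets
  $\{x\in\Pi\cap U:T_x\Pi\subset\cD_i(x)\}$ with $i$ relevant cover the connected manifold
  $\Pi\cap U$. So one of them equals $\Pi\cap U$, and $F_i$ is constant there.
\end{proof}

A $(c,\sigma)$-\emph{form} is a quadratic form $\Q(f)=\int\Q_z(f)\,dz$, where $z$ runs over a
measure space, each $\Q_z$ is a non-negative Hermitian form, and $\Q_z(f)$ depends only on the
restriction of $f$ to $\Pi_z+B_\sigma$ for a measurable family of $c$-flats $\Pi_z$. We assume that
$$
  \|\Q\|_E:=\sup\{\Q(f):\ \supp f\subset E,\ \|f\|_p\leq 1\}
$$
is finite for all $E$. We write $[E]:=|E|/|B_1|$, and $\varrho(E)$ is the longest semi-axis of $E$.

\begin{prop}\label{prop:partition}
  Assume (A), $2<q<\infty$, $0\leq c<d$, $\eps>0$, and let $\beta$ be as in \eqref{eq:beta}. Then
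  for every $(c,\sigma)$-form with $\sigma\leq 1$ there is an ellipsoid $E$ with $\varrho(E)\leq 1$
  and $\sigma\leq[E]\les\sigma$ such that
  \begin{equation}\label{eq:partition}
    \|\Q\|_{B_1}\leq[E]^{-\eps}\varrho(E)^{-\beta}\|\Q\|_E .
  \end{equation}
\end{prop}
\begin{proof}
  \textbf{Step 1:} It suffices to find $\sigma_0>0$ such that every $(c,\sigma_0)$-form satisfies
  \eqref{eq:partition} for some $E$ with $\varrho(E)\leq\frac12$ and $[E]\geq\sigma_0$. Indeed, if
  $\varrho(E)\leq 1$, then mapping $E$ onto $B_1$ turns a $(c,\sigma)$-form into a
  $(c,\sigma/[E])$-form. Under composition of affine maps $[\,\cdot\,]$ is multiplicative and
  $\varrho$ is submultiplicative. So we can iterate until $[E]<\sigma/\sigma_0$ for the first time.

  Suppose that there is no such $\sigma_0$. Then there are $(c,\sigma_j)$-forms $\Q^j$ with
  $\sigma_j\to 0$, $\|\Q^j\|_{B_1}=1$ and
  \begin{equation}\label{eq:children}
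    \|\Q^j\|_E\leq[E]^\eps\varrho(E)^\beta
    \qquad\text{whenever }\varrho(E)\leq\tfrac12,\ [E]\geq\sigma_j.
  \end{equation}
  Choose $f_j$ supported in $B_1$ with $\|f_j\|_p=1$ and $\Q^j(f_j)\to 1$. We may assume that
  $|f_j|^p\,dx$ converges weakly to a probability measure $\nu$.

  \textbf{Step 2:} Let $\mathcal G$ be the compact space of $c$-flats that meet $B_1$. For compact
  sets $X\subset B_1$ and $\cC\subset\mathcal G$ define
  $$
    \Theta(X,\cC):=\inf_{U,\,\mathcal U}\ \limsup_{j\to\infty}\ \sup_{U'\subset U}
    \Big(\int_{\{\Pi^j_z\in\mathcal U\}}\Q^j_z(f_j\ind_{U'})\,dz\Big)^{1/2}.
  $$
  Here $U$ and $\mathcal U$ are open neighbourhoods of $X$ in $\R^d$ and of $\cC$ in the space of
  all $c$-flats, and $U'$ is measurable. We have $\Theta(B_1,\mathcal G)=1$, and we will reach a
  contradiction by proving $\Theta(B_1,\mathcal G)=0$.

  The function $\Theta$ is monotone and subadditive in each variable, and
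  $\Theta(X,\cC)\leq\nu(X)^{1/p}$. Removing from $X$ a neighbourhood of a compact subset $X'$ we find
  \begin{equation}\label{eq:inner}
    \Theta(X,\cC)\leq\Theta(X',\cC)+\nu(X\setminus X')^{1/p}.
  \end{equation}
  Next let $X_1,\ldots,X_l$ be disjoint compact sets, where $X_i$ lies in the interior of an
  ellipsoid $E_i$ with $\varrho(E_i)\leq\frac12$. Assume that every flat in $\cC$ meets at most $m$
  of them. By compactness this remains true for small neighbourhoods of the $X_i$ and for thin
  neighbourhoods of all flats close to $\cC$. The Cauchy-Schwarz Inequality for each $\Q_z^j$ and
  \eqref{eq:children} give
  \begin{equation}\label{eq:crossing}
    \Theta\Big(\bigcup_iX_i,\cC\Big)^2
    \leq m\sum_i[E_i]^\eps\varrho(E_i)^\beta\,\nu(X_i)^{1+\theta}.
  \end{equation}

  We now split off, in order of increasing dimension, the irreducible real varieties that carry a
  positive part of the remaining mass. This shows that $\nu$ is carried by countably many Borel
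  sets, each of which lies in an irreducible real variety $Y$ and meets all varieties of smaller
  dimension in $\nu$-null sets. The case $Y=\R^d$ is included. By \eqref{eq:inner}, subadditivity
  and inner regularity it suffices to prove $\Theta(X,\mathcal G)=0$ for a compact subset $X$ of
  such a Borel set. We may also assume that $X$ lies in an arbitrarily small neighbourhood of a
  point of $Y$ outside any prescribed proper subvariety.

  If $Y$ lies in a hyperplane, we use \eqref{eq:crossing} with $l=1$ and $[E_1]\to 0$. So we assume
  from now on that $Y$ spans $\R^d$, and we put $y:=\dim Y$.

  \textbf{Step 3:} We claim that $\Theta(X,\cC)=0$ if all $\Pi\in\cC$ that meet $X$ satisfy
  $\dim(\Pi\cap Y)\leq c'$, where
  \begin{equation}\label{eq:numerics}
    0\leq c'\leq\beta+\theta y .
  \end{equation}
  Near $X$ the variety is a Lipschitz graph over a coordinate space $\R^y$, and the projection of
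  $\nu|_X$ vanishes on algebraic hypersurfaces. Let $L$ be large. By polynomial partitioning
  \cite{GK,Gu} there is a non-zero polynomial $g$ on $\R^y$ of degree $O(L)$ such that all
  components of $\{g\neq 0\}$ have projected measure $O(L^{-y})$. We multiply $g$ by $O(L)$ linear
  factors that define a grid of mesh $1/L$. The parts of $X$ above the components then have diameter
  $O(1/L)$, and they exhaust $X$ up to a null set.

  A real variety of dimension at most $c'$ that is defined in bounded degree is cut by $\{g=0\}$
  into $O(L^{c'})$ connected components \cite{BB}. So every $\Pi\in\cC$ meets $O(L^{c'})$ of the
  parts. Applying \eqref{eq:crossing} to compact subsets of the parts and then \eqref{eq:inner}, we
  get
  $$
    \Theta(X,\cC)^2\les L^{c'-d\eps-\beta-\theta y}\to 0\qquad(L\to\infty).
  $$

  \textbf{Step 4:} We check \eqref{eq:numerics}. It is trivial for $c'=0$. Put $h:=\frac{d+c}2$. If
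  $1\leq c'\leq c$ and $c'h\leq cy$, then it holds because
  $$
    \beta+\theta y\geq\frac{c'}{c}\big((c-\theta h)_++\theta h\big)\geq c'.
  $$
  Taking $c'=c$ and $\cC=\mathcal G$, we are done if $c=0$ or $y\geq h$. So assume $c\geq 1$ and
  $y<h$.

  A flat $\Pi\not\subset Y$ satisfies $\dim(\Pi\cap Y)\leq c':=\min\{c,y\}-1$, since $Y$ is
  irreducible and spans $\R^d$. For this $c'$, condition \eqref{eq:numerics} follows from (A).
  Indeed, for $d\leq 6$ we have
  $$
    c(2y-c')\geq(c'+1)(c'+2)\geq 6c'\geq dc',
  $$
  which is $c'h\leq cy$. For $7\leq d\leq 9$ we have $\theta\leq\frac2{d-2}$. If $c'\geq 1$ and
  $e:=c-c'$, then $2(h-y)\leq d+e-3\leq e(d-2)$, and hence
  $\beta+\theta y-c'\geq e-\theta(h-y)\geq 0$.

  Thus $\Theta(X,\cC)=0$ for every compact $\cC$ that is disjoint from the compact set
  $$
    \cC_Y:=\{\Pi\in\mathcal G:\ \Pi\subset Y,\ \Pi\cap X\neq\emptyset\}.
  $$
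  Since $\Theta$ is defined through neighbourhoods, it only remains to show $\Theta(X,\cC_Y)=0$.

  \textbf{Step 5:} If $\cC_Y\neq\emptyset$, then $y>c$. The inequality $y<h$ says $y-c<d-y$. It
  gives $2(y-c)<d-c\leq 8$, so $y-c\leq 3$. Hence Lemma~\ref{lem:foliation} applies to the
  complexification of $Y$, and we may assume $X\subset U$. Then $\cC_Y$ is the union of the finitely
  many compact sets $\cC_i$ of those $\Pi\in\cC_Y$ for which $F_i$ is constant on $\Pi\cap U$.

  The fibres of $F_i$ lie in hyperplanes, so the image of $\nu|_X$ under $F_i$ has no atoms. We
  partition the target of $F_i$ into finitely many Borel sets of measure at most $\eta$, and we
  partition $X$ into their preimages. Every $\Pi\in\cC_i$ meets just one preimage. Now
  \eqref{eq:crossing} with $m=1$ and \eqref{eq:inner} give $\Theta(X,\cC_i)^2\leq\eta^\theta$.
  Letting $\eta\to 0$ finishes the proof.
\end{proof}

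\section{Frequency space analysis}

Let $0<\delta\leq\frac12$. We call $\mu$ an $(n,\delta)$-\emph{tame} measure if it is the image of
Lebesgue measure on a semialgebraic set $G\subset\R^m$ under a polynomial map $\Phi:\R^m\to\R^d$,
where $G$ has complexity at most $n$, $\deg\Phi\leq n$, both $G$ and $\Phi(G)$ lie in $B_n$, and
$|G|\geq\delta^n$. Our central estimate is the following.

\begin{thm}\label{thm:main}
  Assume (A) and $\eps>0$. Then all $(n,\delta)$-tame measures $\mu$ and all $S\supset B_\delta$
  satisfy
  $$
    N(\mu,S^*)\leq C(d,q,n,\eps)\,\delta^{-\eps}K(\mu,S).
  $$
\end{thm}

We need two more facts. The first one replaces volumes by semialgebraic functions, and the second
one produces flat discs.

\begin{lem}\label{lem:volume}
  Let $(G_\xi)$ be a semialgebraic family of subsets of $B_n\subset\R^m$. Then there is a
  semialgebraic function $v$ of bounded complexity such that
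  $$
    v(\xi)\leq|G_\xi|\les|\log\tau|^m(v(\xi)+\tau)\qquad(0<\tau\leq\tfrac12).
  $$
\end{lem}
\begin{proof}
  For $G\subset\R^0$ let $v(G)$ be the number of its points. For $G\subset\R^m$ with slices
  $G^s\subset\R^{m-1}$ put $v(G):=\sup_J|J|\inf_{s\in J}v(G^s)$, where $J$ runs over bounded
  intervals. Then $v(\xi):=v(G_\xi)$ is semialgebraic, and $v(G)\leq|G|$ by Fubini's Theorem. Each
  set $\{s:v(G^s)\geq\lambda\}$ consists of $O(1)$ intervals, so it has measure $O(v(G)/\lambda)$.
  Summing over dyadic $\lambda\geq\tau$ gives $\int v(G^s)\,ds\les|\log\tau|\,v(G)+\tau$. The upper
  bound follows by induction on $m$.
\end{proof}

\begin{lem}\label{lem:discs}
  Let $A\subset\R^d$ be bounded and semialgebraic, $\dim A\leq k$, $1\leq k\leq d$ and $\ell\geq 1$.
  Then there are a semialgebraic set $A'\subset\overline A$ of bounded complexity with
  $\dim A'\leq k-1$ and finitely many $k$-dimensional discs $\Delta_j$ of radius $\ell$ such that
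  $$
    A\subset(A'+B_{C\ell^2})\cup\bigcup_j(\Delta_j+B_1),\qquad
    \sum_j\ind_{3\Delta_j+B_2}\les\ind_{A+B_3}.
  $$
  Here $3\Delta_j$ is the concentric dilate, and all bounds are independent of $\ell$.
\end{lem}
\begin{proof}
  Up to a set of smaller dimension, $A$ is a union of $O(1)$ graphs of semialgebraic $C^2$ maps
  $\phi$ over open subsets $U$ of coordinate $k$-planes, with $|D\phi|\leq C_d$. Fix a small
  $\eta=\eta(d)>0$. After a further decomposition, each second derivative of each component of
  $\phi$ is either $>\eta\ell^{-2}$ on all of $U$, or $<-\eta\ell^{-2}$ on all of $U$, or bounded by
  $\eta\ell^{-2}$ in modulus on all of $U$. Let $A'$ consist of the discarded sets and the frontiers
  of the graphs.

  Call $w\in U$ good if $w+B_{C_1\ell^2}\subset U$, where $C_1$ is large in terms of $C_d/\eta$.
  Points above the other $w$ lie in $A'+B_{C\ell^2}$. If $U$ contains a good point, the bound for
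  $D\phi$ rules out the first two alternatives. So the tangent disc of radius $3\ell$ at a good
  point stays within vertical distance one of the graph. We take the tangent discs above a maximal
  $\ell/(1+C_d)$-separated set of good points in each $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  For $q=2$ the claim follows from Lemma~\ref{lem:basic} and Plancherel's Theorem, and for
  $q=\infty$ it is trivial. Let $2<q<\infty$ and $0<\eps<1$. We argue by induction on $d$, the case
  $d=0$ being trivial. Note that (A) passes from $d$ to $d-1$.

  \textbf{Step 1:} Suppose that $S$ has a semi-axis of length $s\geq 1$, say in direction $e_d$. Let
  $\pi$ be the projection that forgets $\xi_d$. If $\supp f\subset S^*$, then the slices
  $f(\cdot,x_d)$ are supported in $(\pi S)^*$ and vanish for $|x_d|>1/s$. The inequalities of
  Minkowski and H\"older give
  $$
    N(\mu,S^*)\les s^{-2/q}N(\pi_*\mu,(\pi S)^*).
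  $$
  Testing $\mu$ on ellipsoids comparable to $R'\times[-ns,ns]$ gives
  $K(\pi_*\mu,\pi S)\les s^{2/q}K(\mu,S)$. Since $\pi_*\mu$ is tame, the theorem for such $S$
  follows from the theorem in $\R^{d-1}$.

  \textbf{Step 2:} For $t\geq-\frac12$ consider the statement
  \begin{itemize}
    \item[$H(t)$:] for every $n$, all $(n,\delta)$-tame $\mu$ and all $S\supset B_\delta$ with
    $[S]\geq\delta^t$ satisfy $N(\mu,S^*)\les_{n,t}\delta^{-\eps(1+t)}K(\mu,S)$.
  \end{itemize}
  Since $\eps$ is arbitrary, it suffices to prove $H(d)$. By Step~1, $H(t)$ is true for $t<0$. Put
  $$
    \tau_1:=\frac{\eps}{4d^2},\qquad\tau_{k+1}:=\frac{\eps\tau_k}{32d^2},\qquad
    \ell_k:=\delta^{-\tau_k}.
  $$
  These choices ensure
  \begin{equation}\label{eq:scales}
    \prod_{l=1}^d\ell_l^{2d}\leq\delta^{-\eps/2},\qquad
    \prod_{l=k+1}^d\ell_l^{2d}\leq\ell_k^{\eps/16}.
  \end{equation}
  For $t\geq 0$ we will deduce $H(t)$ from the statements $H(t-\tau_k/4)$, $k=1,\ldots,d$. Then
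  $H(d)$ is reached after a number of steps that depends only on $d$ and $\eps$. We may assume that
  $\delta$ is small and, by Step~1, that $S\subset B_1$. In particular $K(\mu,S)\gtrsim\delta^n$.

  We first pass from measures to sets. Apply Lemma~\ref{lem:volume} to
  $G_\xi=G\cap\Phi^{-1}(\xi+S)$ with $\tau=\delta^{n+2d}$, and put $A_\lambda:=\{v\geq\lambda\}$.
  Then
  $$
    \mu_S\les|\log\delta|^m|S|^{-1}\Big(\tau\ind_{B_{n+1}}+\sum_\lambda\lambda\ind_{A_\lambda}\Big),
  $$
  where $\lambda$ takes $O(|\log\delta|)$ dyadic values. The first term contributes
  $O(|\log\delta|^m\delta^n)$ to $N(\mu_S,S^*)$. Since $\mu(\xi+S)\geq\lambda$ on $A_\lambda$, a
  maximal family of disjoint translates of $S$ centered in $A_\lambda$ shows
  $\lambda|S|^{-1}K(A_\lambda+S,S)\les K(\mu,S)$. By Lemma~\ref{lem:basic} it is therefore enough to
  prove, for non-empty semialgebraic $A\subset B_{n+1}$ and some $\eta=\eta(d,\eps)>0$, that
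  \begin{equation}\label{eq:goal}
    N(A+S,S^*)\les\delta^{\eta-\eps(1+t)}K(A+S,S).
  \end{equation}

  \textbf{Step 3:} We use linear coordinates in which $S=B_1$, and we put $K_0:=K(A+B_1,B_1)$. Then
  $K_0\gtrsim 1$ and $A\subset B_{C/\delta}$. Let $A_d:=A$. For $k=d,\ldots,1$ let $A_{k-1}$ be the
  set $A'$ obtained from Lemma~\ref{lem:discs} for $A_k$ and $\ell_k$. Let $\Omega_k$ be the union
  of the sets $\Delta_j+B_2$ arising at this stage. A ball of radius $C\ell_k^2$ is covered by
  $O(\ell_k^{2d})$ unit balls, so
  $$
    N(A_k+B_1,B_1)\les N(\Omega_k,B_1)+\ell_k^{2d}N(A_{k-1}+B_1,B_1).
  $$
  The set $A_0$ has $O(1)$ points. Hence \eqref{eq:scales} yields
  \begin{equation}\label{eq:strata}
    N(A+B_1,B_1)\les\delta^{-\eps/2}K_0+\sum_{k=1}^d\ell_k^{\eps/16}N(\Omega_k,B_1).
  \end{equation}

  \textbf{Step 4:} Fix $k$ with $\Omega_k\neq\emptyset$, and put $c:=d-k$ and
  $\sigma:=\ell_k^{-1/2}$. Let $\pi_j$ be the orthogonal projection onto the linear space $W_j$
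  parallel to $\Delta_j$. Let $\psi_\sigma$ be the $L^2$-normalized dilate of a fixed radial bump
  function on $\R^k$, supported in $B_\sigma$. Then
  $$
    \Q(f):=\sum_j\int_{W_j}\int_{2\Delta_j+B_2}
    |\mathcal F(\psi_\sigma(\pi_j\,\cdot-z)f)(\xi)|^2\,d\xi\,dz
  $$
  is a $(c,\sigma)$-form whose flats are $z+W_j^\perp$. As in \eqref{eq:gabor},
  $\Q(f)=\int|\hat f|^2w$ with $w=\sum_j\ind_{2\Delta_j+B_2}*\rho_j$, where $\rho_j$ is the
  probability measure $|\hat\psi_\sigma|^2$ on $W_j$. The mass of $\rho_j$ outside $B_{\ell_k}$ is
  smaller than any power of $\delta$. So $w\geq\frac12$ on $\Omega_k$, and Lemma~\ref{lem:discs}
  gives $w\leq C\ind_{A_k+B_3}+w'$ with $\|w'\|_1\les 1$.

  We apply Proposition~\ref{prop:partition} with $\eps/4$ in place of $\eps$. It provides an
  ellipsoid $E$, which we may center at the origin, such that $E\subset B_1$, $[E]\approx\sigma$ and
  \begin{equation}\label{eq:afterpartition}
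    N(\Omega_k,B_1)\les\sigma^{-\eps/4}\varrho(E)^{-\beta}N(A_k+B_3,E)+1 .
  \end{equation}
  For the last term we used $\varrho(E)\geq\sigma$ and the fact that $\|w'\|_1$ is even smaller than
  any power of $\delta$.

  In the original coordinates, $A_k+B_3$ is a semialgebraic set of bounded complexity and bounded
  diameter that contains a ball of radius $\delta$. So it defines a tame measure. In those
  coordinates the polar of $E$ contains $S$, and its normalized volume is
  $\gtrsim\delta^t\sigma^{-1}$, hence at least $\delta^{t-\tau_k/4}$. Thus $H(t-\tau_k/4)$ applies.
  Since $E^*\supset B_{1/\varrho(E)}$ and $A_k\subset\overline A$, Lemma~\ref{lem:cover}(i) gives
  $$
    N(A_k+B_3,E)\les\sigma^{\eps/2}\delta^{-\eps(1+t)}K(A_k+B_3,E^*)
    \les\sigma^{\eps/2}\delta^{-\eps(1+t)}\varrho(E)^{\beta}K_0 .
  $$
  The powers of $\varrho(E)$ cancel in \eqref{eq:afterpartition}, and we obtain
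  $$
    N(\Omega_k,B_1)\les\ell_k^{-\eps/8}\delta^{-\eps(1+t)}K_0 .
  $$
  Together with \eqref{eq:strata} this proves \eqref{eq:goal} with $\eta=\eps\tau_d/16$.
\end{proof}

\section{Gagliardo-Nirenberg inequalities, Proofs of Theorem~\ref{thm:window} and
Theorem~\ref{thm:L2}}

Let $P_1,P_2$ be non-zero polynomials. We first record two necessary conditions for \eqref{eq:GN}.
Let $\hat u$ be an affine image of a fixed bump function, adapted to $R$. All norms on the space of
polynomials of a given degree are equivalent, so $\|P_i(D)u\|_r\approx|R|^{1-1/r}\sup_R|P_i|$. Hence
\eqref{eq:GN} implies
\begin{equation}\label{eq:W}
  |R|^\gamma\les\sup_R|P_1|^{1-\kappa}\,\sup_R|P_2|^\kappa\qquad\text{for all }R.
\end{equation}
Next let $\hat u$ approximate the indicator function of
$\Sigma=\{\xi\in R:|P_1|\leq a,\,|P_2|\leq b\}$ from below. Then $|u|\gtrsim|\Sigma|$ on an
ellipsoid of volume $\approx|R|^{-1}$. For $r_1=r_2=2$, inequality \eqref{eq:GN} therefore implies
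\begin{equation}\label{eq:K}
  K(\{|P_1|\leq a,\,|P_2|\leq b\})^{1/2}\les a^{1-\kappa}b^\kappa\qquad\text{for all }a,b>0.
\end{equation}

For the converse we split $\R^d$, up to a null set, into the non-empty sets among
$$
  \Omega=\{\lambda/2<\langle\xi\rangle\leq\lambda,\ a/2<|P_1|\leq a,\ b/2<|P_2|\leq b\}
$$
with dyadic $\lambda,a,b$. We put
$$
  \Omega':=\{\langle\xi\rangle\leq 2\lambda,\ |P_1|\leq 2a,\ |P_2|\leq 2b\},\qquad
  \Lambda:=\lambda+a^{-1}+b^{-1}.
$$
Since $a,b\les\lambda^C$, we have $\sum_\Omega\Lambda^{-\eps}<\infty$ for every $\eps>0$.

\begin{prop}\label{prop:dyadic}
  Let $|m|\leq\ind_\Omega$ and $\eps>0$. Then
  $$
    \|m(D)u\|_q\les\Lambda^\eps\,\frac{T}{a^{1-\kappa}b^{\kappa}}\,
    \|P_1(D)u\|_{r_1}^{1-\kappa}\|P_2(D)u\|_{r_2}^\kappa .
  $$
  Here $T=V(\Omega')^\gamma$ if $2\leq d\leq 9$ and \eqref{eq:window} holds, and
  $T=K(\Omega')^{1/2}$ if (A) holds and $r_1=r_2=2$.
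\end{prop}
\begin{proof}
  We indicate the exponent by a subscript. By \eqref{eq:duality},
  $$
    \|m(D)u\|_q\leq N_q(\Omega)^{1/2}\|\hat u\|_{L^2(\Omega)},\qquad
    \|\hat u\|_{L^2(\Omega)}\les a^{-1}N_{r_1'}(\Omega)^{1/2}\|P_1(D)u\|_{r_1},
  $$
  and the second bound has an analogue for $P_2$. For $\delta=C^{-1}\Lambda^{-C}$ we have
  $\Omega+B_\delta\subset\Omega'$, so $\ind_\Omega\leq(\ind_{\Omega'})_{B_\delta}$. We dilate
  $\Omega'$ into $B_1$ and apply Lemma~\ref{lem:basic} and Theorem~\ref{thm:main}. This gives
  $N_s(\Omega)\les\Lambda^\eps K_s(\Omega')$ for $s\in\{q,r_1',r_2'\}$. The second case follows since
  $K_2(\Omega')\leq 1$. In the first case Lemma~\ref{lem:cover}(ii) gives
  $K_s(\Omega')\les\Lambda^\eps V(\Omega')^{1-2/s}$, and the exponents add up to $\gamma$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:window} and Theorem~\ref{thm:L2}:} Take $P_1=P$ and
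$P_2=1$. The necessary conditions follow from \eqref{eq:W} and \eqref{eq:K}. Since $|P|$ is
semialgebraic and tends to infinity, we have $\langle\xi\rangle\les(1+|P(\xi)|)^C$. So all pieces
satisfy $b=1$ and $\Lambda\les(a+a^{-1})^C$. The strict inequalities in Theorem~\ref{thm:window},
and likewise the hypothesis that $\kappa$ is an interior point of $I$, give
$Ta^{\kappa-1}\les(a+a^{-1})^{-\eta}$ for some $\eta>0$. Hence the bounds of
Proposition~\ref{prop:dyadic} for $m=\ind_\Omega$ are summable if $\eps$ is small. \qed

\section{Unbounded characteristic sets}

For completely arbitrary polynomials the same two conditions remain decisive if we accept an
arbitrarily small loss. Put $\omega:=\langle\xi\rangle+|P_1|^{-1}+|P_2|^{-1}$.

\begin{thm}\label{thm:unbounded}
  Let $P_1,P_2$ be non-zero polynomials and $\kappa\in[0,1]$. Consider the statement
  \begin{equation}\label{eq:GNeps}
    \|\omega(D)^{-\eps}u\|_q\les\|P_1(D)u\|_{r_1}^{1-\kappa}\|P_2(D)u\|_{r_2}^\kappa
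    \qquad\text{for every }\eps>0.
  \end{equation}
  \begin{itemize}
    \item[(i)] If $2\leq d\leq 9$ and \eqref{eq:window} holds, then
    \eqref{eq:GN} $\Rightarrow$ \eqref{eq:W} $\Rightarrow$ \eqref{eq:GNeps}.
    \item[(ii)] If (A) holds and $r_1=r_2=2$, then
    \eqref{eq:GN} $\Rightarrow$ \eqref{eq:K} $\Rightarrow$ \eqref{eq:GNeps}.
  \end{itemize}
\end{thm}
\begin{proof}
  The first implications were shown above. Either condition gives $T\les a^{1-\kappa}b^\kappa$.
  Since $\omega\approx\Lambda$ on $\Omega$, Proposition~\ref{prop:dyadic} bounds the contribution of
  $\Omega$ by $O(\Lambda^{-\eps/2})$ times the right hand side, and this is summable.
\end{proof}

\section{Fourier restriction, Proof of Theorem~\ref{thm:restriction}}

\noindent\textbf{Proof of (i):} The converse statement is contained in Lemma~\ref{lem:basic}. For
the estimate it suffices to consider $\mu=\Phi_*(\chi\,dy)$, where $\Phi$ is a local parametrization
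of $M$ and $0\leq\chi\in C_0^\infty$. We first show
\begin{equation}\label{eq:smooth}
  N(\mu_{B_\delta})\les\delta^{-\eps}\qquad\text{for all }\eps>0.
\end{equation}
Cover $\supp\chi$ by $O(\delta^{-\eps d})$ cubes $G$ of side $\delta^\eps$. For small $\delta$, the
map $\Phi$ differs on $G$ by at most $\delta$ from a Taylor polynomial $\Phi_G$ of degree
$O(1/\eps)$. The measure $\mu^G:=(\Phi_G)_*(\ind_G\,dy)$ is tame, and
$$
  \mu_{B_\delta}\les\sum_G(\mu^G)_{B_{2\delta}},\qquad K(\mu^G,B_{2\delta})\les K(\sigma_M).
$$
So \eqref{eq:smooth} follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:basic}.

Write $\mu=\sum_{j\geq 0}m_j$, where $\check m_j$ is a smooth truncation of $\check\mu$ to
$\langle x\rangle\approx 2^j$. With $\delta=2^{-j}$, the function $|m_j|$ is dominated by a summable
combination of translates of $\mu_{B_\delta}$. Hence $\|m_j(D)\|_{p\to q}\les 2^{j\eps}$ by
\eqref{eq:duality}. The hypothesis on $\sigma_M$ excludes contact of infinite order between $M$ and
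a hyperplane. So $M$ is of finite type, and $\|m_j(D)\|_{1\to\infty}\les 2^{-j\eta}$ for some
$\eta>0$ by \cite[Chapter~VIII, Theorem~2]{St}. By interpolation the norms $\|m_j(D)\|_{r\to r'}$
are summable for $1\leq r<p$, which is the claim. \qed

\medskip

\noindent\textbf{Proof of (ii):} Let $q=\frac{2(d+1)}{d-1}$. Locally $M$ is the graph of a function
$\phi$, and the measure in question is the image of $|J|^{1/(d+1)}dy$, where $J=\det D^2\phi$. If
$\phi$ is a polynomial, this measure satisfies $K\les 1$ with a constant that depends only on $d$
and the degree \cite{Ob}. Indeed, by affine covariance one may take $R=B_1$. Both the area and the
total absolute curvature of the graph in $B_1$ are bounded by B\'ezout's Theorem, so H\"older's
Inequality applies.

For smooth $\phi$ we dominate the measure by a sum over dyadic $\lambda\les 1$ of the images
$\mu^\lambda$ of $\lambda^{1/(d+1)}\zeta(J/\lambda)\chi\,dy$. Here $\zeta\geq 0$ is smooth and
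supported in $\{\frac12\leq|s|\leq 2\}$. We claim that \eqref{eq:smooth} holds for $\mu^\lambda$
uniformly in $\lambda$. If $\lambda<\delta^{d(d+1)}$, this is clear because the total mass is
$O(\delta^d)$. Otherwise we approximate $\phi$ on the doubled cubes $2G$ by polynomials $\phi_G$ of
degree $O(1/\eps)$ with $C^2$-error at most $\delta^{d(d+1)+1}$. We then argue as before with the
sets $\{y\in 2G:|\det D^2\phi_G|\geq\lambda/4\}$. Whenever $G$ meets $\{|J|\geq\lambda/2\}$, such a
set contains a ball of radius $\gtrsim\delta^{d(d+1)}$. So it defines a tame measure, and this
measure satisfies $K\les\lambda^{-1/(d+1)}$.

Finally, a decomposition into balls of radius $\approx\lambda^C$ and van der Corput's Lemma give
$$
  |\widehat{\mu^\lambda}(x)|
  \les\min\{\lambda^{\frac1{d+1}},\lambda^{-C}\langle x\rangle^{-\frac12}\}
  \les\lambda^\eta\langle x\rangle^{-\eta}
$$
for some $\eta>0$. Interpolation as in (i) now yields bounds that are summable in both $j$ and
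$\lambda$. \qed

\medskip

We conjecture that Theorem~\ref{thm:main} holds for all $d$ and all $q\geq 2$. This would remove the
restrictions on the dimension from all our results. A further idea is needed, because
Lemma~\ref{lem:foliation} fails for $y-c=4$. The adjoint variety of the group $G_2$ has dimension
five, and its lines span a contact distribution. A general projection of it gives a counterexample
to that lemma in $\C^{10}$.

\end{document}
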